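\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,tabularx,enumitem}
\usepackage[numbers,sort&compress]{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{construction}{Construction}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\LS}{\lambda_{\mathrm{LS}}}
\newcommand{\IT}{\lambda_{\mathrm{IT}}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\poly}{poly}
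\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\bin}{bin}
\DeclareMathOperator{\cur}{cur}
\DeclareMathOperator{\prev}{prev}
\DeclareMathOperator{\Tag}{tag}
\DeclareMathOperator{\Nb}{Nb}

\title{\textbf{Matching Running-Time Lower Bounds for\\ Smooth Nonconvex Optimization}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the time needed to find an $\eps$-stationary point of a smooth nonconvex function when the algorithm reads the whole description of the function and pays for all of its computation. Let $\omega_p$ be the best exponent $a$ for which time $\poly(|f|)\,\eps^{-a}$ suffices, where $|f|$ is the description length and $f$ has bounded initial gap and Lipschitz derivatives of orders $1,\ldots,p$. Assuming the randomized strong exponential time hypothesis, indistinguishability obfuscation and an injective pseudorandom generator, we prove
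\[
 \omega_1=2,\qquad \omega_2=\frac32,\qquad \omega_p=\frac43\quad\text{for every }p\ge3.
\]
Gradient descent and cubic Newton therefore remain optimal outside the oracle model. In contrast, the query rate $\eps^{-(p+1)/p}$ of high-order methods cannot be attained as a running time for any $p\ge4$. For approximate local minima we prove, with no assumption, that the time exponent is the same for all $p\ge3$. Both results come from an unconditional reduction that stores $T$ steps of a verifiable computation in a small quartic polynomial, at accuracy about $T^{-3/4}$.
\end{abstract}

\section{Introduction}

We consider the problem of finding a point $x$ with $\|\nabla f(x)\|\le\eps$, where $f:\R^d\to\R$ has bounded initial gap and Lipschitz derivatives of orders $1,\ldots,p$. Lower bounds for this problem usually count oracle calls. They are meant to tell us whether faster algorithms exist, but they hide the formula for $f$ and they leave computation between calls free. We ask which rates are optimal when the formula is public and computation is charged.

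The query complexity in high dimension is now well understood. With access to derivatives through order $p$, it is $\Theta(\eps^{-(p+1)/p})$ \citep{NP06,Birgin17,CDHS20}. With values and gradients alone and a Lipschitz Hessian, the upper bound $O(\eps^{-7/4})$ of Li and Lin \citep{LiLin23} was matched for deterministic algorithms by Zhou \citep{Zhou26} and for randomized algorithms by Zhang et al.\ \citep{Zhang26a}.

These lower bounds work by concealing directions in $\R^d$, and an algorithm that is handed the directions is not constrained by them. The upper bounds have a different gap. A method of order $p\ge3$ must solve a nonconvex polynomial subproblem in every iteration, and the cost of doing so is not counted. The best running time we know with polynomial dependence on $d$ is Hinder's $\eps^{-4/3}$, up to logarithms, which uses a Lipschitz third derivative \citep{Hinder18}. It does not improve as $p$ grows, although the query exponent tends to $1$.

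We determine the running-time exponent for every $p$, under standard assumptions from fine-grained complexity and cryptography. It agrees with the query exponent $(p+1)/p$ for $p\le3$ and then stays at $4/3$. For $p\ge3$ the hard function is a quartic polynomial on a cube that contains all of its $\eps$-stationary points. One fourth-order query reveals this polynomial, so its difficulty is purely computational. Some assumption is unavoidable, since every time exponent is zero if $\mathrm P=\mathrm{NP}$. The reduction itself needs none. For approximate local minima it gives an unconditional identity between the time exponent and the exponent of generic discrete local search. Table~\ref{tab:related} compares the rates, and Theorems~\ref{thm:main} and~\ref{thm:loc} are the formal statements.

\begin{table}[!htbp]
\centering
\small
\setlength{\belowcaptionskip}{8pt}
\caption{Exponents of $1/\eps$ for stationarity under Lipschitz derivatives of orders $1,\ldots,p$. Query bounds are dimension-free. Time bounds allow any polynomial factor in the size of the function. The last row is conditional on the hypotheses of Theorem~\ref{thm:main}.}
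\label{tab:related}
\renewcommand{\arraystretch}{1.18}
\begin{tabularx}{\linewidth}{@{}Xcccc@{}}
\toprule
Bound & $p=1$ & $p=2$ & $p=3$ & $p\ge4$\\
\midrule
\multicolumn{5}{@{}l}{\textit{Oracle calls, with free computation}}\\
Gradients, tight \citep{CDHS17,CDHS20,LiLin23,Zhou26,Zhang26a,Zhang26b,ZSS26} & $2$ & $7/4$ & $5/3$ & $5/3$\\
Derivatives through order $p$, tight \citep{NP06,Birgin17,CDHS20} & $2$ & $3/2$ & $4/3$ & $(p+1)/p$\\
\midrule
\multicolumn{5}{@{}l}{\textit{Running time, with the function given explicitly}}\\
Upper bounds \citep{NP06,Hinder18} & $2$ & $3/2$ & $4/3$ & $4/3$\\
\textbf{Lower bounds, this paper} (Theorem~\ref{thm:main}) & $\mathbf{2}$ & $\mathbf{3/2}$ & $\mathbf{4/3}$ & $\mathbf{4/3}$\\
\bottomrule
\end{tabularx}
\end{table}

\paragraph{Proof idea.}
We make stationarity equivalent to finishing a long computation whose intermediate states can be checked. The objective has a constant number of levels of registers. Each level stores checkpoints and reuses the level below to travel between them, so both the dimension and the decrease in value per step stay small. This gives a cubic polynomial on a cube. Chains of squarings then replace the faces of the cube by quartic terms. A quartic has no derivatives beyond the fourth, so further smoothness requirements do not restrict it. Cryptography enters only at the end, to make the states of an arbitrary computation checkable. Section~\ref{sec:model} states the results and Section~\ref{sec:strategy} explains the scaling.

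\section{Related Work}

\paragraph{Oracle lower bounds.}
Carmon et al.\ \citep{CDHS20} prove the exponent $(p+1)/p$ by hiding a long chain of orthogonal directions. The sharp first-order bounds \citep{Zhou26,Zhang26a,Zhang26b,ZSS26} also use large dimension. In \citep{Zhang26a}, each link of the chain additionally costs the solution of a linear system. This extra cost is at most a polynomial factor in $d$; see Adil et al.\ \citep{Adil25} for the gradient--Hessian trade-off. Wu et al.\ \citep{Wu26} prove lower bounds for that trade-off already in logarithmic dimension. None of these results applies to an algorithm that reads the description of $f$. Moreover, no query lower bound for the order-$p$ oracle can reach the exponent $4/3$ when $p\ge4$.

\paragraph{Implementing high-order methods.}
Nesterov \citep{Nesterov21} shows that regularized Taylor models of convex functions can be made convex. Ahmadi, Chaudhry and Zhang \citep{ACZ24} obtain high-order local convergence with polynomial work per iteration. For global nonconvex guarantees, Hinder \citep{Hinder18} combines cutting planes with the ``convex until proven guilty'' principle of \citep{CDHS17}. Our upper bound is a deterministic version of Hinder's argument. We include it only to have it in the bit model and in the form of a local search problem.

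\paragraph{Completeness for total search classes.}
Finding an approximate KKT point in a box is complete for $\mathrm{PPAD}\cap\mathrm{PLS}$ \citep{FGHS23}, even for quadratic objectives \citep{FGHS24}. On an unrestricted domain, finding first-order or second-order stationary points is PLS-complete \citep{HZ23,Kontogiannis24}. These theorems are evidence against running times polynomial in $\log(1/\eps)$. Their reductions take $\eps$ exponentially small in the size of the discrete instance, so they do not identify a power of $1/\eps$. We borrow the evaluation of Boolean gates by geometrically decreasing weights from the PLS literature \citep{JPY88,Krentel89,SY91}. Nested counters driven by an energy function appear in the study of Hopfield networks \citep{SO03}. The new requirements here are that the total weight be nearly linear in the number of steps, and that all approximate stationary points of an unconstrained quartic be accounted for.

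\paragraph{Cryptographic hardness of local search.}
Bitansky, Paneth and Rosen \citep{BPR15} use obfuscation to build a long line of verifiable states. Later work weakens the assumptions and reaches continuous and discrete local search \citep{GPS16,HY17,CHKPRR19,BG20}. Our chain problem is a variant of the relaxed verifiable line of \citep{CHKPRR19}. Section~\ref{sec:crypto} assembles known techniques: punctured programs \citep{SW14} and hybrid arguments ordered by a pebble game \citep{Bennett89,GS18,AL18}.

\section{Problem Setup and Main Results}\label{sec:model}

We define the continuous problems first, and then the discrete problems against which their cost is measured.

\subsection{Function class and computational model}

For an integer $p\ge1$, let $\cF_p$ contain all $f\in C^p(\R^d)$, for all $d$, such that
\[
 f(0)-\inf f\le1,\qquad \Lip(D^rf)\le1\quad(1\le r\le p).
\]
Vectors carry the Euclidean norm and derivatives the operator norm. Throughout,
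\[
 q:=\min\{p+1,4\},\qquad \alpha_p:=\frac q{q-1}=\max\Big\{\frac{p+1}p,\frac43\Big\}.
\]
A point $x$ is \emph{$\eps$-stationary} if $\|\nabla f(x)\|\le\eps$. For $p\ge2$ it is an \emph{$\eps$-local minimum} if also $\nabla^2f(x)\succeq-\eps^{(q-2)/(q-1)}I$. The curvature tolerance is thus $\eps^{1/2}$ for $p=2$ and $\eps^{2/3}$ for all $p\ge3$.

An \emph{explicit} function has the form
\begin{equation}\label{eq:explicit}
 f(x)=P\big(\sigma_1(x_1),\ldots,\sigma_d(x_d)\big)+\sum_{i=1}^d\psi_i(x_i),
\end{equation}
where $P$ is a polynomial of degree at most four and $\sigma_i,\psi_i$ are univariate piecewise polynomials. All coefficients and breakpoints are rational and are listed in the input, whose bit length is $|f|$. A narrow format makes the lower bounds stronger. The theorems are unchanged for any wider format in which $f$, its gradient and (for $p\ge2$) its Hessian can be evaluated at rational points in polynomial time.

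Algorithms are randomized RAM programs that succeed with probability at least $2/3$ on each input. Let $\omega_p$ be the infimum of all $a\ge0$ such that, for some $C$, an algorithm finds a rational $\eps$-stationary point of any explicit $f\in\cF_p$ in time $O(|f|^C\eps^{-a})$. Here $\eps<1$ is a power of two given in the input. Define $\omega_p^{\loc}$ in the same way for $\eps$-local minima.

We use two discrete problems, each with a length parameter $T$ written in binary.
\begin{itemize}[leftmargin=2em]
\item \emph{Iteration.} Given a Boolean circuit $\Gamma:\{0,1\}^r\to\{0,1\}^r$ and a string $x_0$, compute the $T$th iterate $\Gamma^T(x_0)$.
\item \emph{Local search.} Given circuits $\Nb:\{0,1\}^r\to\{0,1\}^r$ and $\Phi:\{0,1\}^r\to\{0,\ldots,T\}$, find $v$ with $\Phi(\Nb(v))\le\Phi(v)$.
\end{itemize}
Let $\IT$ and $\LS$ be the infima of the exponents $a\ge0$ for which these problems can be solved in time $\poly(\text{input size})\,T^a$. Local search is solved by iterating the improving move $T$ times, so $\LS\le\IT\le1$.

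The randomized strong exponential time hypothesis (SETH) \citep{IP01} says that for every $\eta>0$ there is a $k$ such that $k$-SAT on $n$ variables has no randomized $O(2^{(1-\eta)n})$-time algorithm. It implies $\IT=1$. Indeed, exhaustive search is the $2^n$-fold iteration of a small circuit that tests one assignment, updates a flag and increments a counter.

\begin{assumption}[Obfuscation]\label{ass:io}
The following exist, with security against nonuniform polynomial-size distinguishers in the security parameter $\kappa$.
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item An indistinguishability obfuscator \citep{Barak12}. This is a probabilistic polynomial-time map $\cO$ from circuits to equivalent circuits, whose outputs on any two equivalent circuits of the same polynomial size are indistinguishable.
\item An injective pseudorandom generator $G:\{0,1\}^\kappa\to\{0,1\}^{2\kappa}$.
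\end{enumerate}
\end{assumption}

Jain, Lin and Sahai \citep{JLS21} construct (i) from well-studied hardness assumptions, and any one-way permutation gives (ii).

\subsection{Running-time lower bounds}

\begin{theorem}[Time exponent of stationarity]\label{thm:main}
Under Assumption~\ref{ass:io}, $\omega_p=\alpha_p\IT$ for every $p\ge1$. If randomized SETH also holds, then
\[
 \omega_1=2,\qquad\omega_2=\frac32,\qquad\omega_p=\frac43\quad(p\ge3).
\]
\end{theorem}

The first assertion says that any one of these rates can be improved by a power of $\eps$ exactly when every iterated computation can be shortened by a power of its length. The second has a direct consequence for the method of Birgin et al.\ \citep{Birgin17}, which takes $O(\eps^{-(p+1)/p})$ iterations. For $p\ge4$, its iterations cannot be implemented in time $\poly(|f|)\,\eps^{-a}$ each with $a<1/3-1/p$.

\begin{theorem}[Unconditional equivalence for local minima]\label{thm:loc}
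For every $p\ge2$, $\omega_p^{\loc}=\alpha_p\LS$. In particular, $\omega_p^{\loc}=\omega_3^{\loc}=\frac89\,\omega_2^{\loc}$ for all $p\ge3$.
\end{theorem}

Both lower bounds pass through the following search problem.

\begin{definition}[Verifiable chain]\label{def:chain}
A chain of length $T\ge2$ consists of circuits $V(t,v)$ and $S(t,v)$, for $0\le t\le T$, and a string $v_0$ with $V(0,v_0)=1$. Its size $n_0\ge\log_2T$ is the length of this description. Call $v$ \emph{valid at step $t$} if $V(t,v)=1$. A \emph{solution} is any one of:
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item a \emph{terminal}: a string valid at step $T$;
\item a \emph{dead end}: a string $v$ valid at a step $t<T$ such that $S(t,v)$ is not valid at step $t+1$;
\item a \emph{fork}: two different strings valid at the same step.
\end{enumerate}
\end{definition}

\begin{theorem}[Exponent-preserving reduction]\label{thm:reduction}
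For every $p\ge1$ and $\eta>0$ there are a constant $C$ and a deterministic algorithm with the following properties. Given a chain, it runs in time $O(n_0^CT^\eta)$ and outputs an explicit $f\in\cF_p$ and an accuracy $\eps$ with
\[
 \eps^{-\alpha_p}=O(n_0^CT^{1+\eta}).
\]
A solution of the chain can be computed within the same time bound from the signs of the coordinates of any $\eps$-stationary point of $f$. If $p\ge2$ and the point is an $\eps$-local minimum, the solution is a terminal or a dead end. If $p\ge3$, then $f$ is a quartic polynomial on $[-2,2]^d$, and this cube contains all its $\eps$-stationary points.
\end{theorem}

\section{Proof Strategy and Parameter Calibration}\label{sec:strategy}

\subsection{Why the exponent stops at \texorpdfstring{$4/3$}{4/3}}

Suppose that a bit is stored in a coordinate of amplitude $w$, and that changing it lowers the objective by $E$. The resulting gradient has size $E/w$. If the bit is confined by a smooth cutoff at scale $w$, a Lipschitz $p$th derivative forces $E\lesssim w^{p+1}$. If it is confined by a quartic polynomial, we need only $E\lesssim w^4$, whatever $p$ is. The better choice allows $E\asymp w^q$. To fit $T$ changes into a unit gap we take $E\asymp1/T$, which gives
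\[
 \eps\asymp E/w\asymp T^{-(q-1)/q}=T^{-1/\alpha_p}.
\]

Three things are needed to make this calculation a reduction. First, the dimension must be far below $T$, so coordinates must be reused. We use $h$ levels, each with $k\approx T^{1/h}$ registers. A level must dominate the one below, and we arrange that the ratio of their weights is $k$ times a polynomial in $n_0$. A ratio of $k^2$ would already lose the exponent.

Second, a weak level must be able to write into a strong one. A register therefore has no strong term acting on it until it is close to a valid checkpoint. At that point a lock variable switches the strong term on.

Third, this last property relies on variables resting exactly on faces of a cube, and a polynomial has no faces. Repeated squaring supplies a quartic substitute whose error is small enough.

\subsection{Parameter calibration}

Fix a positive integer $h$; it will depend only on $p$ and $\eta$. We first subdivide the steps of the chain so that validity is expressed by linear equations and the successor is computed by shallow formulas. Write $\bin(\tau)$ for the vector of binary digits of $\tau$.

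\begin{lemma}[Normal form]\label{lem:normal}
From a chain one can compute, in time $\poly(n_0+h)$, the following objects: a power of two $\mu$; integers $b\le n$ with $2^b\ge2^{h+2}\mu T$; an integer system $Az=\beta$ in $n$ unknowns; coordinate projections $\cur,\prev:\R^n\to\R^b$; and a map $\Sigma:\{0,1\}^n\to\{0,1\}^n$ whose output bits are NAND formulas of depth at most $D=O(\log(n_0+h))$. Call the Boolean solutions of $Az=\beta$ \emph{states}. Then:
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item $A$ has at most $n$ rows, each of $\ell_1$-norm at most $5$, and $\|\beta\|_\infty\le2$.
\item States correspond bijectively, and efficiently in both directions, to pairs $(\tau,v)$ with $0\le\tau<2^b$ and $v$ valid at step $\min\{\lfloor\tau/\mu\rfloor,T\}$. We call $\tau$ the \emph{time} of the state $z$. It satisfies $\cur z=\bin(\tau)$ and $\prev z=\bin((\tau-1)\bmod2^b)$.
\item If $z$ is a state of time $\tau<2^b-1$, then $\Sigma(z)$ is a state of time $\tau+1$ or the string $v$ of $z$ is a dead end.
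\end{enumerate}
\end{lemma}

The proof is a tableau construction and is given in Appendix~\ref{app:normal}. Let $z_0$ be the state corresponding to $(0,v_0)$. Let $k$ be the least power of two with $k^h\ge\mu T$. Then $k\ge2$ and $k^h<2^h\mu T$, so $4k^h\le2^b$. Set
\begin{equation}\label{eq:weights}
\begin{gathered}
 \theta:=\frac1{1000n},\qquad \Lambda:=4000\,n\,8^D,\\
 G_j:=(k\Lambda^3)^{j-1},\qquad B_j:=k^2\Lambda^4G_j,\qquad E_j:=\Lambda^2B_j .
\end{gathered}
\end{equation}
Thus $\Lambda\le\poly(n_0+h)$, and adjacent levels are related by
\begin{equation}\label{eq:adjacent}
 kE_{j-1}=kG_{j+1}=B_j/\Lambda .
\end{equation}
Finally, put $\Xi:=(k\Lambda)^8$ and $\zeta:=1/(4\Xi)$. Let $m$ be the least even integer for which $\delta:=2^{-m/2}\le\zeta/1000$. The factors $\Xi$ and $1/\delta$ are fixed powers of $k\Lambda$, and they are paid once for the whole construction.

\section{The Hard Instance}

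We construct a cubic polynomial on a cube, describe its approximate KKT points, and then remove the constraints.

\subsection{A cubic polynomial with reusable registers}

\begin{construction}[Checkpoint hierarchy]\label{con:cubic}
For $1\le j\le h$, \emph{level $j$} owns these variables:
\begin{itemize}[leftmargin=2em]
\item registers $u_{j,i}\in[0,1]^n$ and locks $\ell_{j,i}\in[0,1]$, for $1\le i\le k$;
\item selectors $s_{j,i}\in[0,1]$, for $0\le i\le k$;
\item a context $c_{j-1}\in[0,1]^n$, which it passes to the level below.
\end{itemize}
Level $1$ also owns a variable $g\in[0,1]$ for each gate of the formulas for $\Sigma$, whose leaves read $c_0$ or constants. Let $g',g''$ be the inputs of $g$, and let $e(g)$ be its distance from the output gate of its formula. Let $o_1$ be the vector of output gates. We abbreviate
\[
 c_h:=z_0,\qquad u_{j,0}:=c_j,\qquad \ell_{j,0}:=1,\qquad o_j:=c_{j-2}\quad(j\ge2),
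\]
and define
\begin{align*}
 \nu_{j,i}&:=\langle u_{j,i},\1-u_{j,i}\rangle+\|Au_{j,i}-\beta\|^2
   +\big\|\prev u_{j,i}-\cur c_j-\bin(ik^{j-1}-1)\big\|^2,\\
 \pi_{j,i}&:=1-2\ell_{j,i}+2\sum_{i'>i}\ell_{j,i'} .
\end{align*}
The polynomial is $\cH:=H_0+H_1+\cdots+H_h$, where
\begin{align*}
 H_0&:=\frac{B_1}\Lambda\sum_g4^{e(g)}\,g\,(2g'+2g''-3),\\
 H_j&:=\underbrace{E_j\sum_{i=1}^k\ell_{j,i}(\nu_{j,i}-\theta)}_{\text{lock}}
 +\underbrace{\Lambda B_j\sum_{i=0}^ks_{j,i}\pi_{j,i}}_{\text{select}}\\
 &\qquad+\underbrace{B_j\Big\langle c_{j-1},\1-2\sum_{i=0}^ks_{j,i}u_{j,i}\Big\rangle}_{\text{copy}}
 +\underbrace{G_j\sum_{i=1}^k\langle u_{j,i},\1-2o_j\rangle}_{\text{guide}} .
\end{align*}
\end{construction}

The degree of $\cH$ is three. Let $N$ be the number of its variables. Register $(j,i)$ is meant to hold a state $ik^{j-1}$ time units later than $c_j$. The selectors pass the latest locked register down, and the guide brings the result of the lower level back up.

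\begin{lemma}[Neighborhood of a checkpoint]\label{lem:well}
Suppose that $c_j$ is a state whose time $\tau_j$ is a multiple of $k^j$, with $\tau_j+k^j<2^b$. Then $\nu_{j,i}=0$ if $u_{j,i}$ is a state of time $\tau_j+ik^{j-1}$. Conversely, suppose that $\nu_{j,i}\le2\theta$. Then the Boolean rounding $z$ of $u:=u_{j,i}$ is a state of that time, $\|u-z\|_1\le4\theta$, and
\begin{equation}\label{eq:inward}
 (1-2z_a)\,\frac{\partial\nu_{j,i}}{\partial u_a}\ge\frac12,
 \qquad \frac{\partial^2\nu_{j,i}}{\partial u_a^2}\le100n\qquad(1\le a\le n).
\end{equation}
\end{lemma}

\begin{proof}
Write $\nu_{j,i}=\langle u,\1-u\rangle+\|Mu-\beta'\|^2$. Here $\beta'$ is integral, and $M$ has at most $2n$ integer rows of $\ell_1$-norm at most $5$. Adding $ik^{j-1}-1<k^j$ to $\tau_j$ produces no binary carry. Hence the Boolean solutions of $Mz=\beta'$ are exactly the states of time $\tau_j+ik^{j-1}$. This proves the first assertion.

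Now let $\nu_{j,i}\le2\theta$. Since $|u_a-z_a|\le2u_a(1-u_a)$, we have $\|u-z\|_1\le4\theta$. Each entry of $Mz-\beta'$ is an integer of modulus at most $\sqrt{2\theta}+20\theta<1$, so $Mz=\beta'$. The partial derivative in $u_a$ is therefore $1-2u_a+2(M^\top M(u-z))_a$. The entries of $M^\top M$ have modulus at most $50n$. This bounds the second derivative, and it shows that the first expression in \eqref{eq:inward} is at least $1-8\theta-400n\theta\ge1/2$.
\end{proof}

\subsection{Settled points finish the chain}

Call a point of $[0,1]^N$ \emph{settled} if every scalar variable $x$ of every level $j$ obeys
\begin{equation}\label{eq:settled}
 \partial_x\cH\ge G_j\ \Longrightarrow\ x=0,
 \qquad
 \partial_x\cH\le-G_j\ \Longrightarrow\ x=1 .
\end{equation}
We analyze such a point in two passes. The first goes from the top level down and shows that the contexts are states.

\begin{lemma}[Contexts are states]\label{lem:down}
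At a settled point, each $c_j$ is a state whose time $\tau_j$ is a multiple of $k^j$ and is at most $\sum_{j<j'\le h}k^{j'}$. Moreover $o_1=\Sigma(c_0)$, and the following hold for $1\le j\le h$.
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item For $i\ge1$: if $\ell_{j,i}>0$ then $\nu_{j,i}\le2\theta$, and if $\nu_{j,i}=0$ then $\ell_{j,i}=1$.
\item Every index $i\ge0$ is either \emph{open}, meaning $\ell_{j,i}<1/(4k)$, or \emph{locked}, meaning that $\ell_{j,i}=1$ and $u_{j,i}$ is a state of time $\tau_j+ik^{j-1}$.
\item Let $i_j$ be the largest locked index. Then $s_{j,i}=0$ for $i\ne i_j$, and $c_{j-1}=u_{j,i_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The claim about $c_j$ holds for $j=h$. Assume it for some $j\ge1$, so that Lemma~\ref{lem:well} applies, and drop the subscript $j$ from $u,\ell,s,\nu,\pi$.

\emph{Selectors.} The derivative $\partial_{s_i}\cH$ differs from $\Lambda B_j\pi_i$ by at most $2nB_j$. Hence
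\begin{equation}\label{eq:selector}
 \pi_i\ge\tfrac12\ \Longrightarrow\ s_i=0,\qquad \pi_i\le-\tfrac12\ \Longrightarrow\ s_i=1 .
\end{equation}

\emph{Locks.} We prove (i) and (ii) by increasing induction on $i$. Index $0$ is locked by convention. Let $i\ge1$. Among the indices $i'<i$, all open ones and all locked ones except the last have $\pi_{i'}\ge1/2$. By \eqref{eq:selector}, at most one $s_{i'}$ with $i'<i$ is nonzero. In
\[
 \partial_{\ell_i}\cH=E_j(\nu_i-\theta)+2\Lambda B_j\Big(\sum_{i'<i}s_{i'}-s_i\Big),
\]
the second term thus has modulus at most $2\Lambda B_j\le\theta E_j/2$. Since $\theta E_j/2\ge G_j$, condition \eqref{eq:settled} gives (i).

Suppose that $\ell_i\ge1/(4k)$, and let $z$ be the state supplied by (i) and Lemma~\ref{lem:well}. The register $u_i$ occurs only in the lock, copy and guide terms of $H_j$, so
\[
 (1-2z_a)\,\partial_{u_{i,a}}\cH\ge\tfrac12E_j\ell_i-2B_js_i-G_j .
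\]
If $\ell_i\ge1/4$, the right side is at least $E_j/8-2B_j-G_j\ge G_j$. If $\ell_i<1/4$, then $s_i=0$ by \eqref{eq:selector}, and the right side is at least $E_j/(8k)-G_j\ge G_j$. In both cases $u_i=z$. Then $\nu_i=0$ and $\ell_i=1$, which proves (ii).

\emph{The next context.} By (ii), $\pi_{i_j}\le-1+2k/(4k)=-1/2$, while $\pi_i\ge1/2$ for all other $i$. Thus $s_{i_j}=1$ and the other selectors vanish. The copy term of $H_j$ contributes $B_j(1-2u_{i_j,a})=\pm B_j$ to the derivative in the $a$th coordinate of $c_{j-1}$.

For $j\ge2$, the other contributions come from the lock and copy terms of $H_{j-1}$ and from the guide term of $H_{j+1}$, if it exists. By \eqref{eq:adjacent} they total at most
\[
 4kE_{j-1}+2B_{j-1}+2kG_{j+1}\le8B_j/\Lambda\le B_j/2 .
\]
For $j=1$ they come from $H_0$ and the guide term of $H_2$, and total at most $(2n8^D+2)B_1/\Lambda\le B_1/2$. Hence $c_{j-1}=u_{i_j}$. This is a state of time
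\begin{equation}\label{eq:times}
 \tau_{j-1}=\tau_j+i_jk^{j-1},
\end{equation}
which proves (iii) and completes the induction on $j$.

\emph{Gates.} Let $g$ have Boolean inputs, and put $Y=4^{e(g)}B_1/\Lambda$. Its own term has derivative $Y$ if both inputs equal $1$, and at most $-Y$ otherwise. The only other term containing $g$ belongs to its parent or, for an output gate, is the guide term of $H_1$. Either one contributes at most $Y/2$ in modulus, and $Y/2\ge G_1$. So $g$ is the NAND of its inputs. Induction from the leaves gives $o_1=\Sigma(c_0)$.
\end{proof}

The second pass goes upward. It shows that a level can stop early only at a fork, and that such a point is a saddle.

\begin{lemma}[Completion or fork]\label{lem:up}
At a settled point, at least one of the following holds.
\begin{enumerate}[label=(\alph*),leftmargin=2.5em]
\item The state $c_{h-1}$ encodes a terminal, or the state $c_0$ encodes a dead end.
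\item For some $j$ and $i$, the rounding of $u_{j,i}$ and the vector $o_j$ are different states of the same time, so they encode a fork. In addition, there is a vector $\xi$ with $\|\xi\|_\infty\le1$ and $\xi^\top\nabla^2\cH\,\xi\le-G_j$. It is supported on two variables of level $j$ whose values lie in $(0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $c_0$ encodes no dead end and that (b) fails. We show by induction on $j$ that $o_j$ is a state of time $\tau_{j-1}+k^{j-1}$ and that $i_j=k$. For $j=1$, the first claim is Lemma~\ref{lem:normal}(iii). For larger $j$ it follows from $o_j=c_{j-2}$, $i_{j-1}=k$ and \eqref{eq:times}.

Suppose that $i_j<k$. Put $i=i_j+1$, and write $u,\ell,\nu$ for the quantities with index $(j,i)$. This index is open and its selector is zero, so
\begin{equation}\label{eq:guided}
 \partial_{u_a}\cH=E_j\ell\,\partial_{u_a}\nu+G_j(1-2o_{j,a}).
\end{equation}
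Since $\ell\ne1$, Lemma~\ref{lem:down}(i) gives $\nu\ne0$. By \eqref{eq:times}, $o_j$ has time $\tau_j+ik^{j-1}$. If $\ell>0$, then $u$ rounds to a state $z$ of that same time, and \eqref{eq:inward} holds.

If $\ell=0$, or if $\ell>0$ and $z=o_j$, then \eqref{eq:guided} gives $(1-2o_{j,a})\partial_{u_a}\cH\ge G_j$ for every $a$. Hence $u=o_j$ and $\nu=0$, a contradiction.

So $0<\ell<1$ and $z\ne o_j$. Since $\nu\ne0$, some coordinate has $0<|u_a-z_a|\le4\theta$, and then $u_a\in(0,1)$. By \eqref{eq:inward},
\[
 \partial_\ell^2\cH=0,\qquad(1-2z_a)\,\partial_\ell\partial_{u_a}\cH\ge E_j/2,\qquad\partial_{u_a}^2\cH\le100nE_j .
\]
Let $\xi$ have entry $1$ at $\ell$ and entry $-(1-2z_a)/(200n)$ at $u_a$. Then $\xi^\top\nabla^2\cH\,\xi\le-E_j/(400n)\le-G_j$. This is (b), again a contradiction.

Therefore $i_j=k$ for all $j$. In particular, $c_{h-1}$ has time $k^h\ge\mu T$ and encodes a terminal.
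\end{proof}

\subsection{Replacing the faces by quartic walls}

It is convenient to center the cube. Define
\[
 H(x):=\cH\big((\1+x)/2\big)-\cH(\1/2),\qquad x\in\R^N,
\]
and give a coordinate $x_i$ of level $j$ the \emph{weight} $W_i:=\Xi G_j$. We record two facts.
\begin{enumerate}[label=(H\arabic*),leftmargin=3.2em]
\item\label{H1} The coefficients of the monomials of $H$ that contain $x_i$ have absolute sum at most $W_i$.
\item\label{H2} Let $\bar x\in[-1,1]^N$. Suppose that $\partial_iH(\bar x)\le\zeta W_i$ whenever $\bar x_i>-1$, and that $\partial_iH(\bar x)\ge-\zeta W_i$ whenever $\bar x_i<1$. Then $(\1+\bar x)/2$ is settled.
\end{enumerate}
For \ref{H1}, the absolute coefficient sum of $\nu_{j,i}-\theta$ is at most $61n$. That of $H_j$ is then at most $k^4\Lambda^7G_j$, and that of $H_0$ is at most $B_1$. A variable of level $j$ occurs only in $H_{j-1}$, in $H_j$, and in the guide term of $H_{j+1}$, whose sum is at most $3nkG_{j+1}$. Centering replaces each monomial by a convex combination of its divisors, so it preserves the bound. Fact \ref{H2} holds because $\zeta W_i=G_j/4$ and centering halves each derivative.

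For $y=(y_0,\ldots,y_m)$, put $y_{m+1}:=0$ and define the \emph{wall}
\[
 \Omega(y):=\frac12\sum_{r=1}^{m+1}\rho_r^2,\qquad \rho_r:=y_{r-1}^2-y_r .
\]
Repeated squaring is a familiar way to obtain very flat polynomials of low degree. Here it confines $y_0$ to roughly $[-1,1]$ and exerts almost no force in the interior. The derivatives are
\begin{equation}\label{eq:wall-grad}
 \partial_0\Omega=2y_0\rho_1,\qquad
 \partial_r\Omega=2y_r\rho_{r+1}-\rho_r=y_r(1+2\rho_{r+1})-y_{r-1}^2\quad(1\le r\le m).
\end{equation}
For each $i\le N$, introduce new variables $y_{i,1},\ldots,y_{i,m}$, all of weight $W_i$, and set
\begin{equation}\label{eq:Q}
 Q:=H(x)+\delta^{-2}\sum_{i=1}^NW_i\,\Omega(x_i,y_{i,1},\ldots,y_{i,m}).
\end{equation}
This is a quartic in $d:=N(m+1)$ variables, which we list as $x_1,\ldots,x_d$ with the original ones first. Call $x\in\R^d$ \emph{quiet} if, for every $i\le d$,
\begin{equation}\label{eq:quiet}
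 \sgn(x_i)\,\partial_iQ\le\delta^{10}W_i,
 \qquad\text{and}\qquad
 |\partial_iQ|\le\delta^{10}W_i\ \text{ whenever }|x_i|\le2 .
\end{equation}
Requiring only one inequality for large coordinates will let us cut $Q$ off.

\begin{lemma}[Quartic walls act as constraints]\label{lem:wall}
Let $x$ be quiet. For $i\le N$, let $\bar x_i=\sgn(x_i)$ if $|x_i|>1-\delta$, and let $\bar x_i=x_i$ otherwise. Then $\|x\|_\infty\le2$, and $(\1+\bar x)/2$ is settled. If this settled point satisfies Lemma~\ref{lem:up}(b), there is a vector $\xi\ne0$, supported on coordinates of one common weight $W_i$, with
\[
 \xi^\top\nabla^2Q(x)\,\xi\le-\delta^5W_i\|\xi\|^2 .
\]
\end{lemma}

\begin{proof}
In the wall of $x_i$, write $y_0=x_i$. For $r\ge1$, quietness says that $\sgn(y_r)\partial_r\Omega\le\delta^{12}$, and that $|\partial_r\Omega|\le\delta^{12}$ if $|y_r|\le2$. Recall that $2^m=\delta^{-2}$ and $\delta\le10^{-3}$.

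\emph{Step 1: the original variables have modulus less than $1+\delta$.}
Suppose that $|y_0|\ge1+\delta$, and put $t=y_0^2-1\ge2\delta$. We claim that $\rho_1>t/2$. If $y_{r-1}^2\ge1+t$ and $\rho_r\le t/2$ for some $r\le m$, then $y_r\ge1+t/2$. It follows that $y_r^2\ge1+t$ and
\[
 \rho_{r+1}\le\frac{\rho_r+\delta^{12}}{2y_r}\le\frac t2 .
\]
If the claim failed, induction would give both $y_m^2\ge1+t$ and $\rho_{m+1}\le t/2$. This is impossible because $\rho_{m+1}=y_m^2$.

Now let $x_i$ have the largest modulus $M$ among the original variables, and suppose that $M\ge1+\delta$. By \ref{H1}, $|\partial_iH|\le3W_iM^2$. Since $M^2-1\ge\delta M$,
\[
 \sgn(x_i)\,\partial_iQ\ge\delta^{-2}W_iM(M^2-1)-3W_iM^2\ge(\delta^{-1}-3)W_iM^2 ,
\]
which contradicts \eqref{eq:quiet}.

\emph{Step 2: the wall variables have modulus at most $2$.}
Otherwise the largest modulus $M>2$ in some wall is attained at an index $r\ge1$. Then $\rho_{r+1}\ge M^2-M$. If $y_r=M$, then $\rho_r\le M^2-M$, so $\partial_r\Omega\ge(2M-1)(M^2-M)$. If $y_r=-M$, then $-\partial_r\Omega=2M\rho_{r+1}+\rho_r\ge M$. Both cases violate quietness. Hence $\|x\|_\infty\le2$, and all the inequalities in \eqref{eq:quiet} are two-sided.

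\emph{Step 3: $\rho_r\ge-\delta^8$ for all $r$.}
We have $\rho_{m+1}\ge0$. Suppose that $\rho_{r+1}\ge-t$ with $t\ge0$. If $y_r<0$, then $\rho_r>0$ by definition. If $y_r\ge0$, then $\rho_r\ge-4t-\delta^{12}$ by \eqref{eq:wall-grad}. Downward induction gives $\rho_r\ge-4^m\delta^{12}=-\delta^8$.

\emph{Step 4: the wall is nearly flat in the interior.}
Suppose that $|y_0|\le1-\delta$. If $|y_{r-1}|\le1$, then \eqref{eq:wall-grad} and Step 3 give
\[
 |y_r|\le\frac{y_{r-1}^2+\delta^{12}}{1-2\delta^8}\le y_{r-1}^2+6\delta^8 .
\]
By induction, $|y_r|\le(1-\delta)^{2^r}+6(2^r-1)\delta^8\le1$. In particular, $|y_m|\le e^{-1/\delta}+6\delta^6\le7\delta^6$. We also have $|\rho_r|\le2|\rho_{r+1}|+\delta^{12}$ and $\rho_{m+1}=y_m^2$. Altogether,
\begin{equation}\label{eq:interior}
 |y_r|\le1,\qquad|y_m|\le7\delta^6,\qquad|\rho_r|\le2^m(y_m^2+\delta^{12})\le50\delta^{10}.
\end{equation}

\emph{Step 5: rounding.}
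The wall contributes $2\delta^{-2}W_ix_i\rho_1$ to $\partial_iQ$. If $\bar x_i>-1$, that is, if $x_i\ge-1+\delta$, Steps 3 and 4 show that this contribution is at least $-4\delta^6W_i$. Thus $\partial_iH(x)\le\delta W_i$. Passing to $\bar x$ moves each coordinate by at most $\delta$. By \ref{H1}, this changes $\partial_iH$ by at most $7\delta W_i$. So $\partial_iH(\bar x)\le8\delta W_i\le\zeta W_i$. The case $\bar x_i<1$ is symmetric, and \ref{H2} applies.

\emph{Step 6: curvature.}
The vector $\xi$ of Lemma~\ref{lem:up}(b) satisfies $\xi^\top\nabla^2H(\bar x)\xi\le-G_j/4=-\zeta W_i$. By \ref{H1}, each of the four relevant Hessian entries changes by at most $6\delta W_i$ between $\bar x$ and $x$. The two supporting coordinates were not rounded, so \eqref{eq:interior} holds in their walls. Extend $\xi$ along each of these walls by $\xi_r=2y_{r-1}\xi_{r-1}$. Then $|\xi_r|\le2^r$, and $\rho_1,\ldots,\rho_m$ have zero derivative in direction $\xi$. The second derivative of $\Omega$ in this direction is therefore
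\[
 (2y_m\xi_m)^2+2\sum_{r=1}^{m+1}\rho_r\xi_{r-1}^2\le196\delta^8+\tfrac{400}3\delta^6\le135\delta^6 .
\]
Hence $\xi^\top\nabla^2Q\,\xi\le(-\zeta+24\delta+270\delta^4)W_i\le-900\delta W_i$. Since $\|\xi\|^2\le3\delta^{-4}$, the last assertion follows.
\end{proof}

\section{Smoothness and Stationarity}

We now give every coordinate its own length scale and cut the quartic off. We check that the result belongs to $\cF_p$ and that the cutoff creates no new stationary points.

\subsection{Membership in the target class}

Let $\chi$ equal $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, with $\chi'(t)$ proportional to $t^{p+1}(1-t)^{p+1}$ on $[0,1]$. Define
\[
 \sigma(t):=\int_0^t\big(1-\chi(|s|-4)\big)\,ds,\qquad \psi(t):=\int_0^{|t|}\chi(s-2)\,ds .
\]
These are $C^{p+1}$ piecewise polynomials with rational data and bounded derivatives of orders $1,\ldots,p+1$. The saturation $\sigma$ is a spline version of the one in \citep{Zhang26a}. It is odd, bounded and nondecreasing, and it is the identity on $[-4,4]$. The even function $\psi\ge0$ vanishes on $[-2,2]$, is nondecreasing on $[0,\infty)$, and has slope $1$ on $[3,\infty)$.

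Let $W:=\max_iW_i=\Xi G_h$. Let $w_i\le1$ be the least power of two that is at least $(W_i/W)^{1/q}$. Set $R_i:=1$ if $p\le2$, and $R_i:=1/w_i$ if $p\ge3$.

\begin{construction}[The objective]\label{con:f}
Let $Z:=C_pd^4\delta^{-2}$, where $C_p$ is a large integer depending only on $p$. Define
\begin{align*}
 F(x)&:=Q\Big(\big(R_i\sigma(x_i/R_i)\big)_{i\le d}\Big)+\sum_{i=1}^dW_iR_i\,\psi(x_i/R_i),\\
 f(X)&:=\frac1{ZW}\,F\big((X_i/w_i)_{i\le d}\big).
\end{align*}
Let $\eps$ be the largest power of two satisfying
\begin{equation}\label{eq:eps}
 \eps\le\Big(\frac{\delta^{10}}{4Z}\Big)^2W^{-(q-1)/q}.
\end{equation}
\end{construction}

The function $f$ has the form \eqref{eq:explicit}. For $p\ge3$ we have $R_iw_i=1$, so $f$ is a quartic polynomial on $[-2,2]^d$.

\begin{proposition}[Function-class membership]\label{prop:smooth}
If $C_p$ is large enough, then $f\in\cF_p$.
\end{proposition}

\begin{proof}
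Consider a monomial of $Q$ with coefficient $c$, and let $w$ be the least $w_i$ among its variables. By \ref{H1} and \eqref{eq:Q}, $|c|\le2\delta^{-2}W_i$ for each of its variables $x_i$. Hence $|c|/W\le2\delta^{-2}w^q$. The monomial contributes to $Zf$ the term $c/W$ times a product of at most four factors $R_i\sigma(X_i/(R_iw_i))$.

If $p\le2$, these factors are bounded and each differentiation costs $O(1/w)$. At most $p+1=q$ differentiations are taken. If $p\ge3$, each factor and its derivatives through order $p+1$ are $O_p(1/w)$, and there are at most $4=q$ factors. In either case the term and its partial derivatives through order $p+1$ are $O_p(\delta^{-2})$. The term involves at most four coordinates, so the operator norms obey the same bound.

The $i$th separable term of $Zf$ is $(W_i/W)R_i\psi(X_i/(R_iw_i))$. The same calculation bounds its derivatives of orders $1,\ldots,p+1$ by $O_p(1)$. There are $O(d^4)$ terms in all. For large $C_p$ we conclude that $\|D^rf\|\le1$ for $2\le r\le p+1$. Since $\psi\ge0$, we also get $f\ge-1$, while $f(0)=0$.
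\end{proof}

\subsection{Decoding a stationary point}

\begin{lemma}[Stationarity implies quietness]\label{lem:stationary}
If $X$ is $\eps$-stationary for $f$, then $x:=(X_i/w_i)_{i\le d}$ is quiet. If $p\ge2$ and $X$ is an $\eps$-local minimum, then the settled point of Lemma~\ref{lem:wall} satisfies Lemma~\ref{lem:up}(a).
\end{lemma}

\begin{proof}
From $W_i\ge1$ and $w_i<2(W_i/W)^{1/q}$ we obtain
\begin{equation}\label{eq:scales}
 \frac{W_i}{Ww_i}\ge\frac12W^{-(q-1)/q},\qquad \frac{W_i}{Ww_i^2}\ge\frac14W^{-(q-2)/q}.
\end{equation}
The first inequality and \eqref{eq:eps} give $|\partial_iF(x)|\le ZWw_i\eps\le\delta^{10}W_i$. Put $\tilde x_i=R_i\sigma(x_i/R_i)$, so that
\[
 \partial_iF(x)=\sigma'(x_i/R_i)\,\partial_iQ(\tilde x)+W_i\,\psi'(x_i/R_i).
\]
There are three cases.
\begin{itemize}[leftmargin=2em]
\item If $|x_i|\le2R_i$, then $\tilde x_i=x_i$ and $|\partial_iQ(\tilde x)|\le\delta^{10}W_i$.
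\item If $2R_i<|x_i|\le4R_i$, then $|\tilde x_i|>2$, $\sigma'=1$ and $\sgn(x_i)\psi'\ge0$. Hence $\sgn(\tilde x_i)\partial_iQ(\tilde x)\le\delta^{10}W_i$.
\item If $|x_i|>4R_i$, then $|\tilde x_i|>2$ and $\sigma'\sgn(\tilde x_i)\partial_iQ(\tilde x)\le(\delta^{10}-1)W_i<0$. Since $\sigma'\ge0$, this gives $\sgn(\tilde x_i)\partial_iQ(\tilde x)<0$.
\end{itemize}
So $\tilde x$ is quiet. Lemma~\ref{lem:wall} gives $\|\tilde x\|_\infty\le2$, and therefore $x=\tilde x$.

In particular, $\nabla^2F(x)=\nabla^2Q(x)$. Suppose that $p\ge2$ and that alternative (b) holds. The direction in Lemma~\ref{lem:wall} is supported on coordinates with a common $w_i$. By \eqref{eq:scales},
\[
 \lambda_{\min}(\nabla^2f(X))\le-\frac{\delta^5W_i}{ZWw_i^2}\le-\frac{\delta^5}{4Z}W^{-(q-2)/q}<-\eps^{(q-2)/(q-1)} .
\]
The last step uses \eqref{eq:eps} and $(q-2)/(q-1)\ge1/2$. Thus $X$ is not an $\eps$-local minimum.
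\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Output the pair $(f,\eps)$ of Construction~\ref{con:f}. It is admissible by Proposition~\ref{prop:smooth}. Let $X$ be $\eps$-stationary. By Lemmas~\ref{lem:stationary} and~\ref{lem:wall}, $X\in[-2,2]^d$, and the signs of its first $N$ coordinates give the Boolean rounding of a settled point. Test the rounded contexts for a terminal or a dead end. If there is none, test the rounded pairs $(u_{j,i},o_j)$ for a fork. Lemma~\ref{lem:up} shows that one of these tests succeeds. Lemma~\ref{lem:stationary} shows that the first succeeds at an $\eps$-local minimum.

It remains to count. There is an absolute constant $C_0$ such that $d$, $1/\delta$, $Z$, $|f|$ and the times for construction and decoding are all $O_p((hk\Lambda)^{C_0})$. Also
\[
 k<2(\mu T)^{1/h},\qquad W=(k\Lambda)^8(k\Lambda^3)^{h-1}\le2^h\mu T\,\Lambda^{3h}(k\Lambda)^8 .
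\]
By \eqref{eq:eps} and $\alpha_p\le2$, we have $\eps^{-\alpha_p}=O(WZ^4\delta^{-40})$. Both $\mu$ and $\Lambda$ are at most $\poly(n_0+h)$. For fixed $h$ and $p$, the running times are therefore $O(n_0^{O(1)}T^{O(1/h)})$, and $\eps^{-\alpha_p}=O(n_0^{O(h)}T^{1+O(1/h)})$. The constants in the exponents are absolute. Choose $h$ large in terms of $\eta$.
\end{proof}

\section{Computational Lower Bound}\label{sec:crypto}

We turn an arbitrary iteration into a chain of the same length whose only solution that can be found efficiently is the correct terminal.

We use one standard consequence of Assumption~\ref{ass:io}(ii), the existence of puncturable pseudorandom functions \citep{BW13,SW14}. This is an efficient keyed family $\mathsf F_K$ with $\kappa$-bit outputs and the following property. For any set $I$ of polynomially many inputs, fixed in advance, one can compute a key $K_I$ that evaluates $\mathsf F_K$ outside $I$. Given $K_I$, the values of $\mathsf F_K$ on $I$ are indistinguishable from independent uniform strings.

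\begin{construction}[Authenticated iteration]\label{con:auth}
Let $(\Gamma,x_0,T)$ be an iteration instance on $r$-bit strings, and write $x_t=\Gamma^t(x_0)$. Draw a key $K$. Writing $x[a]$ for the $a$th bit of $x$, set
\[
 \Tag(t,x):=\big(\mathsf F_K(t,a,x[a])\big)_{1\le a\le r}.
\]
On input $(t,x,\varsigma)$, the circuit $\Pi$ rejects unless $t\le T$ and $\varsigma=\Tag(t,x)$. If it does not reject, it outputs $(\Gamma(x),\Tag(t+1,\Gamma(x)))$. Pad $\Pi$ to the size of the largest circuit in the proof below, which is $\poly(\kappa,|\Gamma|,\log T)$. The chain has successor $S=\cO(\Pi)$ and initial string $v_0=(x_0,\Tag(0,x_0))$. Its verifier $V$ accepts when $S$ does not reject.
\end{construction}

This chain has no dead ends. Call a string $(x,\varsigma)$ a \emph{forgery at step $t$} if it is valid at step $t$ and $x\ne x_t$. Tags are unique, so every fork contains a forgery.

\begin{proposition}[Forgeries are hard to find]\label{prop:forge}
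Under Assumption~\ref{ass:io}, suppose that $|\Gamma|$ and $T$ are bounded by a fixed polynomial in $\kappa$. Then a polynomial-time algorithm that receives the chain outputs a forgery with probability negligible in $\kappa$, uniformly over the instance.
\end{proposition}

\begin{proof}
For $J\subseteq\{0,\ldots,T\}$, let $\Pi_J$ act as $\Pi$ but also reject every input with $t\in J$ and $x\ne x_t$. The strings $x_t$ with $t\in J$ are built into the circuit. We consider only sets of size $O(\log T)$. Suppose that $t\notin J$, and that $t=0$ or $t-1\in J$. We claim that
\begin{equation}\label{eq:toggle}
 (\cO(\Pi_J),v_0)\quad\text{and}\quad(\cO(\Pi_{J\cup\{t\}}),v_0)\quad\text{are indistinguishable.}
\end{equation}

Let $I=\{(t,a,1-x_t[a]):a\le r\}$. By the condition on $t$, neither $v_0$ nor any output of $\Pi_J$ is computed from a value of $\mathsf F_K$ on $I$. These values are used only in the tests $\varsigma_a=\mathsf F_K(t,a,1-x_t[a])$. Replace $K$ by $K_I$, and replace each such test by $G(\varsigma_a)=y_a$, with the built-in constant
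\[
 y_a=G\big(\mathsf F_K(t,a,1-x_t[a])\big).
\]
Since $G$ is injective, the new circuit is equivalent to $\Pi_J$, so the two obfuscations are indistinguishable. By the security of the punctured key, and then of $G$, we may replace the $y_a$ by independent uniform strings. With probability at least $1-r2^{-\kappa}$, none of them lies in the image of $G$. In that case the circuit is equivalent to $\Pi_{J\cup\{t\}}$. One more use of the obfuscator proves \eqref{eq:toggle}.

Regard the elements of $J$ as pebbles, with a permanent pebble at $-1$. By \eqref{eq:toggle}, we may add or remove a pebble whose left neighbor is pebbled. We follow Bennett's strategy \citep{Bennett89}. To toggle a position at distance at most $2^i$ from a pebble, recursively toggle the midpoint, then the target, then the midpoint again. This uses at most $3^i$ moves and $i+1$ additional pebbles. So any given $t\le T$ can be pebbled in $\poly(T)$ moves with $O(\log T)$ pebbles.

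A hybrid argument now shows that $(\cO(\Pi),v_0)$ is indistinguishable from $(\cO(\Pi_J),v_0)$ for some $J$ containing $t$. The latter chain has no forgery at step $t$. A distinguisher that has $x_t$ as advice can recognize such a forgery. Hence one is found in the true chain with negligible probability, and we sum over $t$. The bounds are uniform in $t$ and in the instance because security holds against nonuniform distinguishers.
\end{proof}

\section{Proofs of the Main Theorems}

The upper bounds need a descent step that runs in polynomial time. The following form of Hinder's step \citep{Hinder18} is proved in Appendix~\ref{app:step}.

\begin{lemma}[Polynomial-time descent step]\label{lem:step}
There are $c\in(0,1)$ and a deterministic polynomial-time algorithm that takes an explicit $f\in\cF_p$, a rational point $x$ and an accuracy $\eps$, and returns one of the following:
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
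\item an $\eps$-stationary point, which is an $\eps$-local minimum if $p\ge2$;
\item a rational point $y$ with $\|y-x\|\le1$ and $f(y)\le f(x)-c\,\eps^{\alpha_p}$.
\end{enumerate}
\end{lemma}

\begin{proposition}[Reduction to local search]\label{prop:upper}
We have $\omega_p\le\alpha_p\LS$ for $p\ge1$, and $\omega_p^{\loc}\le\alpha_p\LS$ for $p\ge2$.
\end{proposition}

\begin{proof}
Let $\Delta_0$ be a power of two between $c\eps^{\alpha_p}/4$ and $c\eps^{\alpha_p}/2$. Call $(t,x)$ \emph{legal} if $t\ge0$ is an integer, $x\in(\Delta_0/d)\mathbb Z^d$, $\|x\|\le2t$ and $f(x)\le f(0)-t\Delta_0$. A legal pair has $t\le1/\Delta_0$, so it can be written with $\poly(d,\log(1/\eps))$ bits. Give it potential $t+1$. Give every other string potential $0$ and neighbor $(0,0)$.

To find the neighbor of a legal pair, run Lemma~\ref{lem:step} at $x$. In case (i), the pair is its own neighbor. In case (ii), the neighbor is $(t+1,y')$, where $y'$ is a grid point nearest to $y$. We have $\|y'-y\|\le\Delta_0/2$ and $\|\nabla f(y)\|^2\le2(f(y)-\inf f)\le2$. So $f(y')\le f(y)+\Delta_0$, and the neighbor is legal.

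A solution of this local search instance is therefore a legal pair at which case (i) occurs. The circuits have size $\poly(|f|,\log(1/\eps))$, and $T=O(\eps^{-\alpha_p})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
In view of Proposition~\ref{prop:upper}, we must show that $\alpha_p\LS\le\omega_p^{\loc}$. Given a local search instance, declare $v$ valid at step $t$ if $\Phi(v)\ge t$ or $v$ solves the instance. Let $S(t,v)=v$ if $v$ solves the instance, and let $S(t,v)=\Nb(v)$ otherwise. Take any $v_0$. This chain has no dead ends, and each of its terminals solves the instance.

Suppose that $\eps$-local minima can be found in time $O(|f|^C\eps^{-a})$. Apply Theorem~\ref{thm:reduction} with a parameter that is small in terms of $C$, $a$ and a given $\eta>0$. We obtain a terminal in time $\poly(n_0)\,T^{a/\alpha_p+\eta}$. Since $\eta$ is arbitrary, $\LS\le a/\alpha_p$.
\end{proof}

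\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:upper} gives $\omega_p\le\alpha_p\LS\le\alpha_p\IT$. Conversely, suppose that $\eps$-stationary points can be found in time $O(|f|^C\eps^{-a})$, and fix $\eta>0$. By Theorem~\ref{thm:reduction}, every chain can be solved with probability at least $2/3$ in time $O(n_0^{C'}T^{a/\alpha_p+\eta})$, for some constant $C'$.

Given $(\Gamma,x_0,T)$, apply this solver to Construction~\ref{con:auth} with $\kappa=|\Gamma|+\lceil T^{\eta'}\rceil$. The chain is built in time $\poly(\kappa,\log T)$, for a polynomial that does not depend on $\eta'$. We can therefore fix $\eta'>0$, after $C'$, so small that the total time is $\poly(|\Gamma|)\,T^{a/\alpha_p+2\eta}$. With $\eta'$ fixed, both $T$ and this time are polynomial in $\kappa$, so Proposition~\ref{prop:forge} applies.

A solution of the chain that contains no forgery is the terminal $(x_T,\Tag(T,x_T))$. We thus obtain $\Gamma^T(x_0)$ with probability at least $2/3-o(1)\ge3/5$ once $\kappa$ is large. The finitely many remaining instances are solved directly, and a majority vote over a constant number of runs restores success probability $2/3$. Hence $\IT\le a/\alpha_p+2\eta$ for every $\eta>0$, which proves $\omega_p=\alpha_p\IT$. Under randomized SETH, $\IT=1$.
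\end{proof}

\section{Discussion and Limitations}

The numerical exponents in Theorem~\ref{thm:main} are conditional. SETH is used only through $\IT=1$, and this consequence is necessary because $\omega_p\le\alpha_p\IT$ always holds. Obfuscation is used only in Proposition~\ref{prop:forge}, so any other construction of chains with that property would serve. We do not know whether $\omega_p=\alpha_p\LS$ holds unconditionally. The obstacle in our construction is that a fork can produce a saddle point.

The exponents allow an arbitrary polynomial factor in the size of the function. For the Hessian-Lipschitz class of Zhang et al.\ \citep{Zhang26a}, this factor pays for forming Hessians, which is why the answer is $3/2$ while their dimension-free query exponent is $7/4$. We do not determine the exponent for algorithms that must be nearly linear in $|f|$. Our lower bound of $3/2$ applies to them, but reaching $7/4$ would appear to need a time lower bound for linear systems.

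Finally, the dimension of the hard instances is a small power of $1/\eps$. The theorems do not apply in fixed dimension, where polynomial subproblems can be solved by algebraic methods. They are also worst-case statements and do not limit high-order methods on convex or otherwise structured objectives.

\appendix

\section{Additional Proof Details}

This appendix proves the normal form for chains and the descent step.

\subsection{Proof of Lemma~\ref{lem:normal}}\label{app:normal}

Let $b_0=h+2+\lceil\log_2T\rceil$. Extend the chain to all $b_0$-bit steps by setting $V(t,v)=V(T,v)$ and $S(t,v)=v$ for $t\ge T$. The \emph{tableau} of $(t,v)$ lists $v$ and the values of all gates of $V$ on input $(t,v)$. Let $U$ be a circuit that maps $(t,v)$ to the tableau of $(t+1,S(t,v))$. Order its gates topologically, and pad it to $\mu-1$ gates with $\mu$ a power of two. Put $b=b_0+\log_2\mu$.

For $\tau=\mu t+r$ with $0\le r<\mu$, the \emph{record} of $(\tau,v)$ has four fields:
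\begin{itemize}[leftmargin=2em]
\item the two counters $\bin(\tau)$ and $\bin((\tau-1)\bmod2^b)$;
\item the tableau of $(t,v)$;
\item a work field, containing the values of the first $r$ gates of $U$ on $(t,v)$ followed by zeros.
\end{itemize}
A string is a record with $V(t,v)=1$ exactly when it meets a polynomial number of conditions. Each condition involves a constant number of bits together with at most a comparison or a decrement of the counter. So a NAND circuit $\mathsf{Check}$ of depth $O(\log(n_0+h))$ recognizes these records.

The next record can be computed in the same depth. Increment both counters. If $r<\mu-1$, fill in gate $r+1$ of the work field. If $r=\mu-1$, copy the outputs of $U$ into the tableau field and clear the work field. The result passes $\mathsf{Check}$ unless $r=\mu-1$ and $V(t+1,S(t,v))=0$. In that case $t<T$ and $v$ is a dead end.

Let $z$ consist of a record, the values of all gates of $\mathsf{Check}$ on it, and one slack bit per gate. For Boolean values, the equation
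\[
 g'+g''+2g-s=2
\]
holds if and only if $g$ is the NAND of $g'$ and $g''$ and $s=g'\oplus g''$. Take these equations, together with the equation setting the output of $\mathsf{Check}$ to $1$, as $Az=\beta$. This gives (i) and (ii). The map $\Sigma$ computes the next record and then its gate values and slack bits. It has logarithmic depth, so it unfolds into formulas of polynomial size, each of which we may take to contain at least one gate. This gives (iii). \qed

\subsection{Proof of Lemma~\ref{lem:step}}\label{app:step}

For $p=1$, return $x$ if $\|\nabla f(x)\|\le\eps$. Otherwise move against the gradient by a length between $\eps/2$ and $\eps$. This lowers $f$ by at least $3\eps^2/8$.

For $p\ge2$, let $r=q-1\in\{2,3\}$ and $C_1=24^4$. Let $R$ be the largest power of two that is at most $\eps^{1/r}/(2C_1)$, and put
\[
 \gamma=C_1R^{r-1},\qquad \phi(y)=f(y)+\frac\gamma2\|y-x\|^2,\qquad \mathcal B=\{y:\|y-x\|\le R\}.
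\]
Then $\gamma\le\eps^{(r-1)/r}/2$, $\gamma R\le\eps/2$, and $\nabla\phi$ is $2$-Lipschitz. Moreover, $\gamma R^2$ is at least a constant times $\eps^{\alpha_p}$.

\emph{Cutting planes.} We use the rounded central-cut ellipsoid method \citep[Section~3.2]{GLS88}. Started from $\mathcal B$, it asks for a nonzero rational vector $g_v$ at each of polynomially many rational centers $v$, the first being $x$. In polynomial time it reaches an ellipsoid of volume below any prescribed rational bound. That ellipsoid contains every $u\in\mathcal B$ with $\langle g_v,u-v\rangle\le0$ for all centers $v$.

Take $g_v=v-x$ if $v\notin\mathcal B$; such a cut removes no point of $\mathcal B$. If $v\in\mathcal B$, take $g_v=\nabla\phi(v)$, or any nonzero vector when this gradient vanishes. Use the volume bound $(2\varrho)^d/d!$, where $\varrho=\min\{R,\eps\}/100$. Let $v_*$ minimize $\phi$ among the centers in $\mathcal B$, so that $\phi(v_*)\le f(x)$. If $\|v_*-x\|\ge R/2$, then $f(v_*)\le f(x)-\gamma R^2/8$, and we return $v_*$. If $\|\nabla f(v_*)\|\le\eps$ and $\nabla^2\phi(v_*)\succeq0$, then $v_*$ is an $\eps$-local minimum, and we return it.

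\emph{A line of negative curvature.} In the remaining cases we find a rational $u\in\mathcal B$ with $f(u)\le f(x)$, and a unit vector $e$ parallel to a rational vector, such that $g(t):=f(u+te)$ satisfies
\begin{equation}\label{eq:negline}
 g''(t_0)<-\gamma\quad\text{for some }t_0\in[0,2R].
\end{equation}
If $\nabla^2\phi(v_*)\not\succeq0$, take $u=v_*$ and obtain $e$ by symmetric Gaussian elimination.

Otherwise $\|\nabla f(v_*)\|>\eps$, so $\|\nabla\phi(v_*)\|\ge\eps/2$. Move from $v_*$ against $\nabla\phi(v_*)$ by a length in $[4\varrho,8\varrho]$, reaching a rational point $u_0$. Every $u$ within distance $\varrho$ of $u_0$ lies in $\mathcal B$ and satisfies
\[
 \phi(u)\le\phi(v_*)-\tfrac32\varrho\eps+81\varrho^2<\phi(v_*).
\]
The $2d$ points obtained by changing one coordinate of $u_0$ by $\pm\varrho$ have a convex hull of volume $(2\varrho)^d/d!$. One of them, say $u$, must therefore violate the cut at some center $v\in\mathcal B$. Then $\langle\nabla\phi(v),u-v\rangle\ge0$ and $\phi(u)<\phi(v)$. So $\phi$ is not convex on the segment from $u$ to $v$, which gives \eqref{eq:negline} with $e=(v-u)/\|v-u\|$.

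\emph{Descent along the line.} Let $\mathsf T(t)=f(u)+a_1t+a_2t^2+a_3t^3$ be the Taylor polynomial of $g$ of degree $r$ at $0$, with $a_3=0$ if $r=2$. Then $\mathsf T''(t_0)\le-\gamma+(2R)^{r-1}\le-\gamma/2$. Choose $L\in[6R,12R]$ with $Le$ rational, and put
\[
 \Delta_1=f(u)-\min\{\mathsf T(t):t=\pm L,\pm2L\}.
\]
By this definition,
\[
 |a_1L+a_3L^3|\le a_2L^2+\Delta_1,\qquad|2a_1L+8a_3L^3|\le4a_2L^2+\Delta_1 .
\]
Hence $a_2L^2\ge-\Delta_1$ and $6|a_3|L^3\le6a_2L^2+3\Delta_1$. With $s=t_0/L\in[0,1/3]$, we get
\[
 -\frac{\gamma L^2}2\ge L^2\,\mathsf T''(t_0)\ge(2-6s)a_2L^2-3s\Delta_1\ge-(2-3s)\Delta_1 .
\]
Thus $\Delta_1\ge\gamma L^2/4\ge9\gamma R^2$. At each of the four trial points, the Taylor remainder is at most $(24R)^{r+1}\le\gamma R^2$. The best trial point therefore has value at most $f(x)-8\gamma R^2$, and it lies within distance $25R\le1$ of $x$. Return it. \qed

\end{document}
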